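\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{conj}[prop]{Conjecture}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

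\title{Desingularizing positive scalar curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly Euclidean ($L^\infty$) metric on a closed oriented manifold, with positive scalar curvature outside a singular set of codimension at least three, is a volume preserving intrinsic flat limit of smooth closed manifolds of positive scalar curvature. The convergence is smooth away from the singular set, and the dimension is arbitrary. This establishes a conjecture of Li and Mantoulidis. As an application we determine how far Schoen's conjecture holds for isolated singularities, on oriented manifolds of dimension at least five that are spin or have non-spin universal cover. Whatever the fundamental group, the $\alpha$-invariant is the only obstruction to approximation by smooth metrics of positive scalar curvature on the same manifold.
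\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}

There are two natural tests of whether a singular metric deserves to be said to have positive scalar curvature (PSC). The underlying manifold should carry a smooth PSC metric, or the metric space should be a limit of smooth PSC manifolds. For the second test, Gromov \cite{GrB} and Sormani \cite{So} have proposed the intrinsic flat distance $d_{\cF}$ of Sormani--Wenger \cite{SW}. Li and Mantoulidis \cite{LM} stated a conjecture for each test. In both, $M^n$ is closed and $g$ is an \emph{$L^\infty$ metric with singular set $\cS$}. This means that $\cS$ is compact, $g$ is smooth on $M\setminus\cS$, and
\[ \Lambda^{-1}g_0\le g\le\Lambda g_0 \]
for a smooth metric $g_0$ on $M$ and a constant $\Lambda\geq1$. We write $R(g)$ for the scalar curvature, and recall that the Yamabe invariant $\sigma(M)$ is positive exactly when $M$ has a smooth PSC metric.

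\begin{conj}[Schoen; {\cite[Conjecture 1.5]{LM}}]\label{conj:schoen}
If $\cS$ is a submanifold of codimension $\ge3$, $R(g)\ge0$ on $M\setminus\cS$, and $\sigma(M)\le0$, then $g$ is Ricci-flat and extends smoothly.
\end{conj}

\begin{conj}[{\cite[Section 8.6]{LM}}]\label{conj:LM}
If $n\geq4$, $\cS$ has codimension $\ge3$, and $R(g)>0$ on $M\setminus\cS$, then $(M,g)$ is a $d_{\cF}$-limit of smooth closed PSC manifolds.
\end{conj}

Earlier work falls into two groups.

\begin{center}{\bf Obstructions.}\end{center}

Conjecture \ref{conj:schoen} was proved for $n=3$ in \cite{LM}. For $n=4$, Kazaras \cite{Ka} showed that a manifold with a singular PSC metric receives a map of degree one from a smooth PSC manifold. Cecchini--Frenck--Zeidler \cite{CFZ} disproved the conjecture for all $n\ge8$, in infinitely many dimensions with a single singular point. They also showed that the part of the Rosenberg index which does not come from the trivial group survives isolated singularities. Other specific obstructions survive general singular sets: see Wang--Wang--Xie \cite{WWX} for tori, Bi--Zhu \cite{BZ} for enlargeable manifolds, and Khuri--Wang--Wang \cite{KWW} for the positive mass theorem. Whether a Ricci-flat metric extends is a separate problem, studied by Antonelli--Sz\'ekelyhidi \cite{AS}.

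\begin{center}{\bf Approximation.}\end{center}

Ricci flow smooths $g$ if $g$ is continuous or uniformly close to a smooth metric \cite{LT,BG}. A general $L^\infty$ singularity cannot be smoothed in place \cite[Theorem B]{CFZ}. In \cite{LM,Ka} one cuts out the singular set along a minimal hypersurface and fills the hole, using the classification of PSC manifolds of dimension two or three. In higher dimensions the hypersurface may be singular, and it is not known which PSC manifolds bound PSC manifolds (see \cite{StICM}).

We prove Conjecture \ref{conj:LM} in a stronger form and for a larger class of singular sets.

\begin{defi}\label{defi:thin}
A compact set $\cS\subset M^n$ is \emph{thin} if there are $0\le k<n-3+\frac2n$ and $C$ such that, for all $0<s\leq t$, the part of $\cS$ in any ball of radius $t$ is covered by $C(t/s)^k$ balls of radius $s$. A \emph{singular PSC metric} is an $L^\infty$ metric whose singular set $\cS$ is thin and which has $R(g)>0$ on $M\setminus\cS$.
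\end{defi}

Finite unions of compact submanifolds of codimension $\ge3$ are thin. The bound on $k$ is the one that appears in \cite{BZ}. We regard $(M,g)$ as the metric completion of the length space $(M\setminus\cS,g)$.

\begin{theo}\label{theo:main}
Let $M^n$, $n\ge3$, be closed, connected and oriented, and let $g$ be a singular PSC metric with singular set $\cS$. There are smooth closed connected oriented manifolds $(N_j,g_j)$ with $R(g_j)>0$ such that:
\begin{enumerate}
\item $d_{\cF}((N_j,g_j),(M,g))\to0$;
\item $\Vol(N_j,g_j)\to\Vol(M,g)$;
\item there are embeddings $\iota_j$ into $N_j$ of open sets that exhaust $M\setminus\cS$, with $\iota_j^*g_j\to g$ in $C^\infty_{\mathrm{loc}}(M\setminus\cS)$.
\end{enumerate}
\end{theo}

Properties (1) and (2) together are called \emph{volume preserving intrinsic flat convergence}.

\subsection{Applications to Schoen's conjecture}

Call $\cS$ \emph{$\pi_1$-null} if it has a neighborhood all of whose loops are contractible in $M$. Finite sets and simply connected submanifolds are $\pi_1$-null. For a spin manifold, $\alpha(M)\in KO_n(\mathrm{pt})$ denotes the index of the untwisted Dirac operator. It vanishes if $\sigma(M)>0$.

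\begin{theo}\label{theo:same}
Let $M^n$, $n\ge5$, be closed, connected and oriented. Assume that
\begin{equation}\label{eq:hyp}
\text{the universal cover of $M$ is not spin, or $M$ is spin with $\alpha(M)=0$.}
\end{equation}
Then every singular PSC metric on $M$ with $\pi_1$-null singular set is a volume preserving intrinsic flat limit of smooth PSC metrics on $M$. In particular, if such a metric exists, then $\sigma(M)>0$.
\end{theo}

\begin{coro}\label{coro:schoen}
Let $M$ be as in Theorem \ref{theo:same}, with $\sigma(M)\le0$. If $g$ is an $L^\infty$ metric with thin, $\pi_1$-null singular set $\cS$, and $R(g)\ge0$ on $M\setminus\cS$, then $\Ric(g)\equiv0$ on $M\setminus\cS$.
\end{coro}

Nothing is assumed about $\pi_1(M)$ or about the reason why $\sigma(M)\le0$. The corollary covers every spin manifold of dimension $5\le n\equiv3,5,6,7 \pmod 8$. When $\alpha(M)\neq0$, the simply connected examples of \cite{CFZ} account for every failure:

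\begin{theo}\label{theo:spin}
For a closed connected spin manifold $M^n$, $n\ge5$, the following are equivalent:
\begin{enumerate}
\item $M$ has a singular PSC metric with $\pi_1$-null singular set;
\item $M$ has a singular PSC metric with one singular point;
\item $\sigma(M\#X)>0$ for some closed simply connected spin manifold $X$.
\end{enumerate}
\end{theo}

\begin{rema}
We fill the hole around $\cS$ with copies of the manifold itself, so no classification is needed. First we cut out $\cS$ and make the boundary mean convex by a conformal change that increases the metric and adds little volume. We then attach a long neck of small volume, made by reflecting a thin shell many times, and close it with a conformally collapsed second copy of the exterior. The neck prevents the collapsed copy from shortening distances.

Several ingredients come from elsewhere. Blowing up $\cS$ by a potential follows \cite{LM,Ka,BZ}. Prescribed mean curvature barriers and the smoothing of mean convex boundaries are due to Gromov \cite{Gr4,GrPS}. Cutting off singular sets along mean convex hypersurfaces is an idea of Lohkamp \cite{Lo}, and doubling is due to Gromov--Lawson \cite{GL1}.
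\end{rema}

\section{Thin singular sets}

Fix $M$, $g_0$, $g$ and a nonempty thin set $\cS$. Balls $B_s(x)$, volumes $|\cdot|$ and the function $d=\dist(\cdot,\cS)$ refer to $g_0$. Mean curvature is taken with respect to the outer normal, so that Euclidean balls have $H>0$. We write
\[ a=\frac{4(n-1)}{n-2},\qquad 2^*=\frac{2n}{n-2}. \]
For $\widetilde\gamma=z^{4/(n-2)}\gamma$ we have
\begin{equation}\label{eq:conformal}
R(\widetilde\gamma)=z^{-\frac{n+2}{n-2}}(-a\Delta_\gamma z+R(\gamma)z),\qquad
2H(\widetilde\gamma)=z^{-\frac n{n-2}}(a\,\partial_\nu z+2H(\gamma)z).
\end{equation}
A sequence of sets \emph{exhausts} an open set if each compact subset lies in all but finitely many of them.

Definition \ref{defi:thin} gives
\begin{equation}\label{eq:tube}
|B_t(x)\cap\{d<s\}|\le Ct^ks^{n-k}\qquad(0<s\le t).
\end{equation}
Note that $n-k>2$. In particular $\cH^{n-1}(\cS)=0$, so $M\setminus\cS$ is connected, its length metric $d_g$ is bi-Lipschitz to $d_{g_0}$, and its completion is $M$. Since $n-2-k>\frac{n-2}{n}$, we may fix $p$ with
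\begin{equation}\label{eq:p}
\frac{n-2}{n}<p<n-2-k.
\end{equation}

\begin{lemm}\label{lemm:potential}
There are $r_0,C>0$ and a smooth function $U\ge0$ on $M\setminus\cS$ with
\[ C^{-1}d^{-p}\le U\le Cd^{-p},\qquad -\Delta_gU\ge C^{-1}d^{-p-2}\qquad\text{on }\{0<d<r_0\}. \]
\end{lemm}

\begin{proof}
Let $G$ be the Dirichlet Green's function of $\Delta_g$ on the complement of a closed ball disjoint from $\cS$. By \cite{LSW}, $G(x,y)$ is comparable to $d_{g_0}(x,y)^{2-n}$ for $x,y$ near $\cS$. Take a smooth $f\ge0$ on $M\setminus\cS$ that vanishes outside a small neighborhood of $\cS$ and is comparable to $d^{-p-2}$ on a smaller one. By \eqref{eq:tube} and \eqref{eq:p}, $\int_{B_t(x)}f\le Ct^{n-p-2}$.

Put $U(x)=\int G(x,y)f(y)\,d\Vol_g(y)$. If $\delta=d(x)$ is small, then $B_{\delta/2}(x)$ contributes an amount comparable to $\delta^{-p}$, and the dyadic annulus of radius $2^i\delta$ contributes at most $C(2^i\delta)^{-p}$. Off $\cS$, $U$ is smooth and $-\Delta_gU=f$. Finally, cut $U$ off near the removed ball.
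\end{proof}

The following criterion for convergence is in the spirit of Lakzian--Sormani \cite{LS}.

\begin{lemm}\label{lemm:flat}
Let $M$ be oriented, let $(N_j,g_j)$ be closed, connected and oriented, and let $\iota_j$ be orientation preserving embeddings into $N_j$ of open sets exhausting $M\setminus\cS$. Suppose that $\iota_j^*g_j\to g$ locally uniformly, that $\Vol(N_j,g_j)\to\Vol(M,g)$, and that
\begin{equation}\label{eq:noshort}
\liminf_jd_{g_j}(\iota_jx,\iota_jy)\ge d_g(x,y)\qquad\text{for all }x,y\in M\setminus\cS.
\end{equation}
Then $d_{\cF}((N_j,g_j),(M,g))\to0$.
\end{lemm}

\begin{proof}
Let $\Omega\subset M\setminus\cS$ be a compact smooth domain, and put $d_j(x,y)=d_{g_j}(\iota_jx,\iota_jy)$. The length of each fixed path in $M\setminus\cS$ converges, so $d_j\to d_g$ pointwise by \eqref{eq:noshort}. The $d_j$ are equicontinuous on $\Omega\times\Omega$, so $\lambda_j=\sup_{\Omega\times\Omega}|d_j-d_g|\to0$.

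The maps $x\mapsto d_j(x,\cdot)$ and $x\mapsto d_g(x,\cdot)$ embed $(\Omega,d_j)$ and $(\Omega,d_g)$ isometrically in $\ell^\infty(\Omega)$. They are uniformly Lipschitz and $\lambda_j$-close. The affine homotopy between them gives
\[ d_{\cF}((\Omega,d_j),(\Omega,d_g))\le C\lambda_j(\Vol\Omega+\Area\partial\Omega)\to0. \]
Discarding a region changes a current by at most its volume in the flat norm. By the triangle inequality,
\[ \limsup_jd_{\cF}(N_j,M)\le\limsup_j\Vol(N_j\setminus\iota_j\Omega)+\Vol_g(M\setminus\Omega)=2\Vol_g(M\setminus\Omega). \]
The right side can be made arbitrarily small.
\end{proof}

\section{Smoothing boundaries of prescribed mean curvature}

In this section $\gamma$ is a smooth metric on $M$, $\phi$ is a smooth function, $P_\gamma$ denotes perimeter, and
\[ \cA_\phi(E)=P_\gamma(E)-\int_E\phi\,d\Vol_\gamma. \]
A minimizer $E$ is an \emph{$L$-minimizer} for $L\geq\sup|\phi|$, meaning that $P_\gamma(E)\le P_\gamma(E')+L\Vol_\gamma(E\triangle E')$ for all $E'$. We represent such a set by the closed set whose boundary is the support of its perimeter measure. We use the following standard facts \cite{Ma,Si}.
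\begin{itemize}
\item $\partial E$ is the union of a hypersurface $\reg\partial E$ and a compact set $\sing\partial E$ of dimension $\le n-8$. For a minimizer of $\cA_\phi$, $\reg\partial E$ is smooth with $H=\phi$.
\item The $L$-minimizers form a compact subset of $L^1$, and their blow-ups at a boundary point subconverge to minimizing cones. In either kind of convergence, limits of singular points are singular.
\item A boundary point touched by a ball contained in $E$, or in its complement, is regular.
\end{itemize}

\begin{lemm}\label{lemm:density}
Given $g_0$ and $\Lambda'$ there are $\delta_0,s_0,A>0$ with the following property. Let $s\le s_0$, and suppose $\Lambda'^{-1}g_0\le\gamma\le\Lambda'g_0$ on $B=B_s(x)$.
\begin{enumerate}
\item If $\phi\le\delta_0/s$ on $B$, $|E\cap B|\le2\delta_0s^n$, and $\cA_\phi(E)\le\cA_\phi(E\setminus B_t(x))$ for all $t<s$, then $|E\cap B_{s/2}(x)|=0$.
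\item If $\phi\ge-\delta_0/s$ on $B$, $|B\cap\{\phi<A/s\}|\le\delta_0s^n$, and $\cA_\phi(E)\le\cA_\phi(E\cup B_t(x))$ for all $t<s$, then $|B_{s/2}(x)\setminus E|=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $m(t)=|E\cap B_t(x)|$. The comparison and the isoperimetric inequality give $m^{(n-1)/n}\le Cm'+C\delta_0m/s$ for a.e.\ $t$. For small $\delta_0$ the last term is absorbed, so $(m^{1/n})'\ge c$ wherever $m>0$. As $m(s)\le2\delta_0s^n$, this forces $m(s/2)=0$ if $\delta_0$ is small.

(2) The comparison gives $\int_{B\setminus E}\phi\,d\Vol_\gamma\le Cs^{n-1}$, hence $|B\setminus E|\le(\delta_0+C/A)s^n$. For large $A$, apply (1) to $M\setminus E$ and $-\phi$.
\end{proof}

The next lemma is a soft relative of the estimates of Chodosh--Mantoulidis--Schulze \cite{CMS} for singular sets of foliations.

\begin{lemm}\label{lemm:nested}
Given $\gamma$, $L$ and $\ep>0$, there is $r>0$ such that the following holds. If $Z$ is the union of the singular sets of a family of $L$-minimizers that is totally ordered by inclusion, then $|B_{3r}(Z)|<\ep$.
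\end{lemm}

\begin{proof}
Otherwise there are such families with $|B_{3r_j}(Z_j)|\ge\ep$ and $r_j\to0$. Their closures subconverge, as compact subsets of $L^1$, to a compact totally ordered family. The union $Z$ of its singular sets is compact and contains all limit points of the $Z_j$. Hence $|Z|\ge\ep$.

Let $x$ be a Lebesgue density point of $Z$, with $x\in\sing\partial E$. Blow up $E$ at $x$ to a cone $C$, and choose $y\in\reg\partial C$. By density, $y$ is a limit of points of the rescalings of $Z$. The corresponding members of the family subconverge to a perimeter minimizer $C'$ in $\RR^n$, with $y\in\sing\partial C'$ and with $C'\subset C$ or $C'\supset C$. In either case a ball touches $\partial C'$ at $y$ from one side. So $y$ is regular, a contradiction.
\end{proof}

We need a relative version of Gromov's smoothing \cite{GrPS}, and we include its proof.

\begin{lemm}\label{lemm:smooth}
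Let $\Omega$ be the interior of a set that minimizes $\cA_\phi$ in a neighborhood of its boundary, and let $\rho=\dist_\gamma(\cdot,\partial\Omega)$ on $\overline\Omega$. Let $\Gamma\subset\reg\partial\Omega$ be compact. There are compact smooth domains $\Omega_j\subset\Omega$ exhausting $\Omega$, with $H>\phi-\frac12$ on $\partial\Omega_j$. Moreover $\Gamma$ has a neighborhood $O$ in $\overline\Omega$ on which $\rho$ is smooth and $\Omega_j\cap O=\{\rho\ge s_j\}\cap O$, where $s_j\to0$.
\end{lemm}

\begin{proof}
Let $s$ be small and $K=\{\rho\ge s\}$. A \emph{barrier} is a smooth function $b$ on the closure of an open set $B\subset\{\rho<2s\}$ with two properties: $b<0$ on $K\cap\partial B$, and on $\overline B$ we have $\nabla b\neq0$ and $\Div(\nabla b/|\nabla b|)>\phi-\frac12$.

Every $x\in\partial K$ has a barrier with $b(x)>0$, defined on an arbitrarily small ball. Indeed, a nearest point $x'\in\partial\Omega$ is regular. Take a piece of hypersurface outside $\Omega$, tangent to $\partial\Omega$ at $x'$, with slightly smaller second fundamental form there. It has no focal point on the closed segment from $x'$ to $x$. The normal distance $\rho'$ from it is therefore smooth near $x$, with $\rho'\ge\rho$ and $\rho'(x)=s$. Along the segment the mean curvature of its level sets has derivative at least $\min\Ric(\gamma)$, so it exceeds $\phi(x)-\frac14$ at $x$ if $s$ is small, uniformly in $x$. Take
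\[ b=s-\rho'-\ep\dist_\gamma(x,\cdot)^2+c, \]
choosing first $\ep$, then the ball, then $c>0$ small.

Fix neighborhoods $O\Subset O'\Subset O''$ of $\Gamma$ with $\rho$ smooth on $\overline{O''}$. Let $\zeta$ be smooth, with $\zeta=1$ on $\overline{O'}$ and $\zeta=-1$ on the relative boundary of $O''$. For small $c>0$, the function $b_0=s-\rho+c\zeta$ is a barrier on $O''\cap\{0<\rho<2s\}$, and it is positive on $\partial K\cap\overline{O'}$. Add finitely many barriers $b_i$, with domains disjoint from $O$, so that the sets $\{b_i>0\}$ cover $\partial K$. By Sard's theorem we may add small constants so that, at each point, the $b_i$ that vanish there have linearly independent gradients.

Choose a smooth $\Psi$ with $\Psi=0$ on $(-\infty,-1]$, $\Psi(0)=1$, and $\Psi''\ge\Psi'>0$ on $(-1,\infty)$. For small $\eta$, the function $F=\sum_i\Psi(b_i/\eta)$ is smooth on $K$ when each term is extended by zero, and $F>1$ on $\partial K$. Put $\Omega'=\{x\in K:F\le1\}$. It contains $\{\rho\ge2s\}$, and in $O$ it is a superlevel set of $\rho$.

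Where $F=1$, the nonzero terms have $-\eta<b_i\le0$. For small $\eta$ their gradients are uniformly independent. Thus $\partial\Omega'$ is smooth, with unit normal $\nu=\sum\lambda_i\nabla b_i$ for bounded $\lambda_i\ge0$, and
\[ H\ge\sum_i\lambda_i\big(\Tr_{\nu^\perp}\nabla^2b_i+\eta^{-1}|(\nabla b_i)^\top|^2\big), \]
where $\top$ denotes the part tangent to $\partial\Omega'$. Suppose $H\le\phi-\frac12$ at a sequence of points with $\eta\to0$. Then $\lambda_i|(\nabla b_i)^\top|^2\to0$ for all $i$. In a subsequential limit, each $\nabla b_i$ with $\lambda_i>0$ is parallel to $\nu$. By independence there is exactly one such $i$. Then $\liminf H\ge\Div(\nabla b_i/|\nabla b_i|)>\phi-\frac12$ at the limit point, a contradiction. So $\Omega'$ has the required properties for small $\eta$. Now let $s\to0$.
\end{proof}

\begin{coro}\label{coro:nbhd}
For every small $\ep>0$ there is a compact smooth neighborhood $F\subset\{d<\ep\}$ of $\cS$ such that $H(g)>0$ on $\partial F$ and $\Vol_g(F)\le\ep\dist(\cS,\partial F)$.
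\end{coro}

\begin{proof}
Let $s\ll\ep$. Let $\gamma$ be a smooth pointwise convex combination of $g$ and $g_0$ that equals $g$ on $\{d\ge s\}$. Choose $1\le\phi\le A/s$ with $\phi=A/s$ on $\{d\le4s\}$ and $\phi=1$ on $\{d\ge5s\}$. Let $E$ minimize $\cA_\phi$ among subsets of $\{d\le\ep\}$.

For small $\ep$, the isoperimetric inequality gives $\Vol_\gamma(E)\le\frac12P_\gamma(E)$. Since $\cA_\phi(E)\le\cA_\phi(\emptyset)=0$, \eqref{eq:tube} gives
\[ \Vol_\gamma(E)\le\tfrac12P_\gamma(E)\le\int_M(\phi-1)\,d\Vol_\gamma\le Cs^{n-k-1}=o(s). \]
By Lemma \ref{lemm:density}, $\{d\le3s\}\subset E\subset\{d\le\ep/2\}$ for small $s$. The constraint is therefore inactive. Lemma \ref{lemm:smooth} gives a smooth domain $F$ with $\{d\le2s\}\subset F\subset E$ and $H>\frac12$.
\end{proof}

\section{Excising the singular set, I}\label{sec:I}

From now on $R(g)>0$ on $M\setminus\cS$. In this section and the next we prove the following.

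\begin{prop}\label{prop:excise}
There are compact connected smooth domains $W_i\subset M\setminus\cS$ exhausting $M\setminus\cS$, and smooth functions $v_i\ge1$ on $W_i$, such that:
\begin{enumerate}
\item $\widetilde g_i=v_i^{4/(n-2)}g$ has $R>0$ on $W_i$ and $H>0$ on $\partial W_i$;
\item $v_i\to1$ in $C^\infty_{\mathrm{loc}}(M\setminus\cS)$, and $\|v_i-1\|_{L^{2^*}(W_i)}\to0$.
\end{enumerate}
\end{prop}

The construction depends on a small length $\tau$. Constants in this section are independent of $\tau$.

\subsection{A metric and a barrier function}

Put
\[ w=1+\tau^pU,\qquad\mu=\frac{n}{(n-1)(n-2)},\qquad\gamma=w^{2\mu}g. \]
Formula \eqref{eq:conformal} with $z=w^{n/(2n-2)}$ gives
\[ R(\gamma)=\frac n{n-1}|d\log w|_\gamma^2+V,\qquad V=w^{-2\mu}\Big(R(g)-\frac{2n}{n-2}\frac{\Delta_gw}{w}\Big). \]
By Lemma \ref{lemm:potential}, for small $\tau$ we have $V\ge\frac12w^{-2\mu}R(g)>0$ everywhere. We also have $V\ge c\tau^{-2}$ on $\{2\le w\le3\}$, where $d$ is comparable to $\tau$.

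By \eqref{eq:p}, $\frac n{n-1}+\mu=\frac n{n-2}>\frac1p$. So we can fix $\vartheta\in(0,1)$ such that $\beta=(1-\vartheta)\frac n{n-1}$ satisfies
\begin{equation}\label{eq:beta}
\beta+\mu>1/p.
\end{equation}
Let $\Phi\ge0$ be smooth, with $\Phi(t)=0$ for $t\le2$ and $\Phi(t)=t^\beta$ for $t\ge3$. Put $h=\ep_0\tau^{-1}\Phi(w)$. Then
\[ 2|dh|_\gamma\le\beta|d\log w|_\gamma^2+\beta^{-1}\ep_0^2\tau^{-2}(w\Phi'(w))^2. \]
The last term equals $\beta h^2$ where $w\ge3$. Elsewhere it is at most $(1-\vartheta)V$, once $\ep_0$ is fixed small enough. Hence
\begin{equation}\label{eq:riccati}
2|dh|_\gamma\le(1-\vartheta)\Big(R(\gamma)+\frac n{n-1}h^2\Big).
\end{equation}

We now make $\gamma$ and $h$ smooth on $M$. Let $w_1$ be a large constant, to be fixed below. In the definitions of $\gamma$ and $h$, replace $w$ by $T(w)$, where $T$ is smooth and nondecreasing, $T(t)=t$ for $t\le w_1/2$, and $T(t)=w_1$ for $t\ge2w_1$. Also replace $g$ by a smooth pointwise convex combination of $g$ and $g_0$ that equals $g$ on $\{w\le w_1\}$. We keep the names $\gamma$ and $h$. They are unchanged on $\{w\le w_1/2\}$, and
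\begin{equation}\label{eq:bounds}
C^{-1}g_0\le\gamma\le Cg_0,\qquad0\le h\le C/\tau,\qquad\spt h\subset\{d\le C\tau\}.
\end{equation}

Let $s=\tau w_1^{-1/p}$, and suppose that $w(x)\ge w_1/4$ (we set $w=\infty$ on $\cS$). On $B_s(x)$ we have $cw_1\le T(w)\le w_1$, with $c$ independent of $w_1$. So $w_1^{-2\mu}\gamma$ is comparable to $g_0$ there, independently of $w_1$. Passing to this metric multiplies the prescribed mean curvature by $w_1^\mu$. By \eqref{eq:beta} we can fix $w_1$ so large that
\begin{equation}\label{eq:large}
w_1^\mu h\ge c\,\ep_0w_1^{\beta+\mu-1/p}s^{-1}\ge2A/s\qquad\text{on }B_s(x),
\end{equation}
where $A$ is the corresponding constant of Lemma \ref{lemm:density}.

\subsection{A cut that is mean convex near its own singularities}

\begin{lemm}\label{lemm:cut}
There are a smooth function $0\le h'\le h$ and a minimizer $E$ of $\cA_{h'-1}$ on $(M,\gamma)$ such that $h'=0$ near $\sing\partial E$ and $|\{h'\ne h\}|\le\tau^{2n}$.
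\end{lemm}

\begin{proof}
Take $r$ from Lemma \ref{lemm:nested} with $L=1+\sup h$ and $\ep=\tau^{2n}$. Let $h_0=h$, and let $E_0$ minimize $\cA_{h_0-1}$. Suppose that $h_l$, $E_l$ and points $x_1,\dots,x_l$ have been chosen. If the balls $B_r(x_i)$ cover $\sing\partial E_l$, stop. Otherwise let $x_{l+1}$ be an uncovered singular point. Put $h_{l+1}=(1-\chi)h_l$, where $0\le\chi\le1$ is smooth, equal to $1$ on $B_{2r}(x_{l+1})$, and supported in $B_{3r}(x_{l+1})$.

Let $E'$ minimize $\cA_{h_{l+1}-1}$. Since $h_{l+1}\le h_l$, submodularity of perimeter gives
\[ \cA_{h_{l+1}-1}(E'\cap E_l)+\cA_{h_l-1}(E'\cup E_l)\le\cA_{h_{l+1}-1}(E')+\cA_{h_l-1}(E_l). \]
Thus $E_{l+1}=E'\cap E_l$ also minimizes $\cA_{h_{l+1}-1}$.

The points $x_i$ are $r$-separated, so the process stops. Let $h'$ and $E$ be its last terms. The $E_l$ are nested $L$-minimizers, and $h'=h$ outside the $3r$-neighborhood of their singular sets. The volume bound follows from the choice of $r$.
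\end{proof}

Put $W=M\setminus E$. Its regular boundary has $H=1-h'$. Comparison with the empty set gives
\begin{equation}\label{eq:area}
P_\gamma(E)+\Vol_\gamma(E)\le\int_Mh\,d\Vol_\gamma\le C\tau^{n-k-1}.
\end{equation}
By Lemma \ref{lemm:density}(1), the sets $W$ exhaust $M\setminus\cS$ as $\tau\to0$. By \eqref{eq:large} and Lemma \ref{lemm:density}(2), $\overline W\subset\{w<w_1/4\}$ for small $\tau$. Thus $\overline W$ is a compact subset of $M\setminus\cS$ on which $\gamma=w^{2\mu}g$ and \eqref{eq:riccati} holds.

Until the end of the proof of Proposition \ref{prop:excise}, derivatives and integrals refer to $\gamma$. Let
\[ \cE(\varphi)=\int_Wa|\nabla\varphi|^2+R(\gamma)\varphi^2. \]

\begin{lemm}\label{lemm:coercive}
There are $C,\vartheta_1>0$ such that, for small $\tau$ and all $\varphi\in H^1(W)$,
\[ \|\varphi\|^2_{L^{2^*}(W)}\le C\cE(\varphi),\qquad2\int_{\partial W}h\varphi^2\le(1-\vartheta_1)\cE(\varphi). \]
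Traces are taken on $\reg\partial W$.
\end{lemm}

\begin{proof}
For Lipschitz $\psi\ge0$, compare $E$ with $E\cup\{\psi>t\}$ and integrate in $t$. The coarea formula gives
\begin{equation}\label{eq:trace}
\int_{\partial W}\psi\le\int_W|\nabla\psi|+(1-h')\psi.
\end{equation}
This extends to all $0\le\psi\in W^{1,1}(W)$: truncate $\psi$, cut it off near the compact $\cH^{n-1}$-null set $\sing\partial W$, and mollify.

The Sobolev inequality on $M$ for the BV function $\psi1_W$, together with \eqref{eq:bounds} and \eqref{eq:trace}, gives $\|\psi\|_{L^{n/(n-1)}(W)}\le C\int_W|\nabla\psi|+\psi$. Applied to powers of truncations of $|\varphi|$, this yields
\[ \|\varphi\|_{L^{2^*}(W)}^2\le C\int_W|\nabla\varphi|^2+\varphi^2. \]
For a small fixed $\delta$, H\"older's inequality absorbs the integral of $\varphi^2$ over $\{d<\delta\}$ into the left side. On $\{d\ge\delta\}$ we have $R(\gamma)\ge c>0$. This proves the first assertion.

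Next take $\psi=2h\varphi^2$ in \eqref{eq:trace}:
\[ 2\int_{\partial W}h\varphi^2\le\int_W4h|\varphi||\nabla\varphi|+\big(2|\nabla h|-2h^2+2h+2h(h-h')\big)\varphi^2. \]
We use \eqref{eq:riccati} and
\[ 4h|\varphi||\nabla\varphi|\le(1-2\vartheta_1)a|\nabla\varphi|^2+\frac{n-2}{(1-2\vartheta_1)(n-1)}h^2\varphi^2. \]
The resulting coefficient of $h^2\varphi^2$ is
\[ (1-\vartheta)\frac n{n-1}+\frac{n-2}{(1-2\vartheta_1)(n-1)}-2. \]
It equals $-\vartheta\frac n{n-1}$ when $\vartheta_1=0$, so it is at most $-\vartheta$ for a small fixed $\vartheta_1\in(0,\vartheta/2)$. Since $2h\le\vartheta h^2+\vartheta^{-1}1_{\{h>0\}}$, we obtain
\[ 2\int_{\partial W}h\varphi^2\le(1-2\vartheta_1)\cE(\varphi)+\int_W\big(\vartheta^{-1}1_{\{h>0\}}+2h(h-h')\big)\varphi^2. \]
By \eqref{eq:bounds} and Lemma \ref{lemm:cut}, the function in parentheses tends to zero in $L^{n/2}$ as $\tau\to0$. By the first assertion, the last integral is at most $\vartheta_1\cE(\varphi)$ for small $\tau$.
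\end{proof}

\section{Excising the singular set, II}

Lemma \ref{lemm:coercive} implies that Escobar's quadratic form \cite{Es} is positive on $W$. We now transfer this to smooth domains. These may have very thin parts near $\sing\partial W$, but their boundaries are uniformly mean convex there, and that is enough.

\begin{proof}[Proof of Proposition \ref{prop:excise}]
Fix a small $\tau$. Constants written $C'$ may depend on $\tau$, but not on the index $j$ below. Apply Lemma \ref{lemm:smooth} to $\Omega=W$, with $\phi=1-h'$ and $\Gamma=\partial W\cap\spt h'$. We get smooth domains $\Omega_j$ with $2H>1-2h'$.

Let $Y=-h'\zeta\nabla\rho$, where $\zeta$ is a cutoff supported in $O$ and equal to $1$ near $\Gamma$. Then $\langle Y,\nu\rangle=h'$ on $\reg\partial W$, and on $\partial\Omega_j$ for large $j$. Hence
\begin{equation}\label{eq:flux}
\int_{\partial\Omega_j}h'\psi=\int_{\Omega_j}\Div(\psi Y),\qquad\int_{\partial W}h'\psi=\int_W\Div(\psi Y).
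\end{equation}
In particular, for every $\eta>0$,
\begin{equation}\label{eq:loctrace}
\int_{\partial\Omega_j}h'\varphi^2\le\eta\int_{\Omega_j}|\nabla\varphi|^2+C'_\eta\int_{\Omega_j}\varphi^2.
\end{equation}
The Sobolev inequality for the BV function $\varphi^21_{\Omega_j}$ gives Maz'ya's inequality \cite{Mz},
\begin{equation}\label{eq:mazya}
\|\varphi\|^2_{L^{2n/(n-1)}(\Omega_j)}\le C\Big(\int_{\Omega_j}|\nabla\varphi|^2+\int_{\Omega_j}\varphi^2+\int_{\partial\Omega_j}\varphi^2\Big),
\end{equation}
whose constant does not depend on the domain. Define
\[ Q_j(\varphi)=\int_{\Omega_j}\big(a|\nabla\varphi|^2+R(\gamma)\varphi^2\big)+\int_{\partial\Omega_j}(1-2h')\varphi^2. \]

\begin{claim}
Suppose $\|\varphi_j\|_{L^2(\Omega_j)}$ and $Q_j(\varphi_j)$ are bounded above. Along a subsequence, $\varphi_j1_{\Omega_j}\to\varphi$ in $L^2$ and $1_{\Omega_j}\nabla\varphi_j\rightharpoonup\nabla\varphi$ weakly in $L^2$, where $\varphi\in H^1(W)$ and $\liminf Q_j(\varphi_j)\ge\vartheta_1\cE(\varphi)$.
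\end{claim}

Indeed, by \eqref{eq:loctrace} the right side of \eqref{eq:mazya} is bounded for $\varphi_j$. Rellich's theorem gives convergence on compact subsets of $W$, and \eqref{eq:mazya} prevents loss of $L^2$ mass near $\partial W$. By \eqref{eq:flux}, $\int_{\partial\Omega_j}h'\varphi_j^2\to\int_{\partial W}h'\varphi^2$. Thus $\liminf Q_j(\varphi_j)\ge\cE(\varphi)-2\int_{\partial W}h'\varphi^2$, and the claim follows from Lemma \ref{lemm:coercive}.

Applied to normalized first eigenfunctions, the claim shows that $Q_j\ge c\|\cdot\|^2_{L^2}$ for large $j$. So the Robin problem
\begin{equation}\label{eq:robin}
-a\Delta y_j+R(\gamma)y_j=0\ \text{ in }\Omega_j,\qquad a\,\partial_\nu y_j+(1-2h')y_j=2h'\ \text{ on }\partial\Omega_j
\end{equation}
has a unique smooth solution. Testing with its negative part gives $y_j\ge0$. Testing with $y_j$ gives
\[ Q_j(y_j)=2\int_{\partial\Omega_j}h'y_j\le C'\|y_j\|_{H^1(\Omega_j)}. \]
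With \eqref{eq:loctrace}, this bounds $\|y_j\|_{H^1(\Omega_j)}$ independently of $j$.

For $q\ge2$, testing with $y_j^{q-1}$ gives
\[ \frac{4a(q-1)}{q^2}\int_{\Omega_j}|\nabla y_j^{q/2}|^2+\int_{\partial\Omega_j}y_j^q\le4\int_{\partial\Omega_j}h'(y_j^q+1). \]
By \eqref{eq:loctrace} and \eqref{eq:mazya}, $\|y_j\|^q_{L^{qn/(n-1)}}\le C'_q(1+\|y_j\|_{L^q}^q)$. Thus the $y_j$ are bounded in every $L^q$ with $q<\infty$, and they subconverge in $L^{2^*}$ to the limit $y$ provided by the claim. By \eqref{eq:flux} and Lemma \ref{lemm:coercive},
\[ \vartheta_1\cE(y)\le2\int_{\partial W}h'y\le\Big(2\int_{\partial W}h\Big)^{1/2}\cE(y)^{1/2}. \]
Using \eqref{eq:bounds}, \eqref{eq:area} and Lemma \ref{lemm:coercive} again,
\begin{equation}\label{eq:small}
\|y\|^2_{L^{2^*}(W)}\le C\int_{\partial W}h\le C\tau^{n-k-2},
\end{equation}
with $C$ independent of $\tau$.

Put $z=1+y_j$. By \eqref{eq:robin},
\[ -a\Delta z+R(\gamma)z=R(\gamma)>0,\qquad a\,\partial_\nu z+2Hz>a\,\partial_\nu y_j+(1-2h')(1+y_j)=1. \]
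So $z^{4/(n-2)}\gamma$ has $R>0$ and $H>0$. It equals $v^{4/(n-2)}g$, where $v=w^{n/(2n-2)}z\ge1$.

Finally let $\tau=\tau_i\to0$, choose $j$ sufficiently large for each $i$, and let $W_i$ be the component of $\Omega_j$ containing a fixed point of $M\setminus\cS$. These domains exhaust $M\setminus\cS$, since that set is connected. We have $w\le w_1$ on $W_i$, and $w\to1$ in $C^\infty_{\mathrm{loc}}(M\setminus\cS)$. Conclusion (2) now follows from \eqref{eq:small} and interior estimates for \eqref{eq:robin}.
\end{proof}

Each $W_i$ also provides a filling of its own boundary with small volume.

\begin{lemm}\label{lemm:cap}
For large $i$, $W_i$ carries a metric $\widehat g_i$ with $R>0$ and $H>0$ that induces the same boundary metric as $\widetilde g_i$, and $\Vol(W_i,\widehat g_i)\to0$.
\end{lemm}

\begin{proof}
Fix $\chi\in C_c^\infty(M\setminus\cS)$ with $0\le\chi<R(g)$ and $\chi\not\equiv0$. For large $i$ we have $\chi<R(\widetilde g_i)$. Solve $-a\Delta_{\widetilde g_i}z_i+\chi z_i=0$ with $z_i=1$ on $\partial W_i$. Then $0<z_i\le1$ and $\partial_\nu z_i\ge0$. By \eqref{eq:conformal}, $\widehat g_i=z_i^{4/(n-2)}\widetilde g_i$ has $R>0$ and $H>0$.

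Any subsequential limit $z$ of the $z_i$ is a bounded solution of $-a\Delta_gz+\chi z=0$ on $M\setminus\cS$. By \eqref{eq:tube} there are cutoffs $\zeta_s$, vanishing near $\cS$ and equal to $1$ on $\{d\ge s\}$, with $\int|\nabla\zeta_s|^2\le Cs^{n-k-2}\to0$. Testing with $\zeta_s^2z$ shows that $z$ is constant and $\chi z=0$. So $z_i\to0$ locally uniformly. Since $z_i\le1$ and $v_i^{2^*}1_{W_i}\to1$ in $L^1$, the volume $\int_{W_i}z_i^{2^*}v_i^{2^*}\,d\Vol_g$ tends to zero.
\end{proof}

\section{Proof of main theorems}

We use the following standard gluing result; see \cite{Mi} or \cite[Section 4.4]{BH}. Suppose that a closed manifold is assembled from compact PSC pieces by isometries of their boundaries, and that the two mean curvatures have positive sum along each seam. Then the glued metric is a uniform limit of smooth PSC metrics, which converge smoothly away from the seams.

\begin{proof}[Proof of Theorem \ref{theo:main}]
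Fix a small $\ep>0$, take $F$ from Corollary \ref{coro:nbhd}, and let $\ell=\dist(\cS,\partial F)<1$. Put $A_i=F\cap W_i$, with the metric $\widetilde g_i$. By Proposition \ref{prop:excise} and Lemma \ref{lemm:cap}, the following hold for large $i$.
\begin{itemize}
\item $M\setminus W_i\subset\{d<\ell/2\}$, so that $\partial A_i=\partial W_i\sqcup\partial F$.
\item Both parts of $\partial A_i$ are strictly mean convex. A path in $A_i$ from one to the other has length at least $\Lambda^{-1/2}\ell/2$.
\item $\Vol(A_i)\le2\ep\ell$ and $\Vol(W_i,\widehat g_i)\le\ep$.
\end{itemize}

Let $D$ be the diameter of $(M,d_g)$, and let $m=\lceil\Lambda^{1/2}D/\ell\rceil$. Using $2m$ copies of $A_i$, form
\begin{equation}\label{eq:N}
N=(W_i,\widetilde g_i)\cup_{\partial W_i}A_i\cup_{\partial F}A_i\cup_{\partial W_i}\cdots\cup_{\partial F}A_i\cup_{\partial W_i}(W_i,\widehat g_i).
\end{equation}
All gluing maps are the identity, and the orientations alternate, beginning with that of $M$. Keep only the component that contains the first piece. We call the copies of $A_i$ the neck, and the last piece the cap. Together they have volume at most $4\ep(\Lambda^{1/2}D+1)+\ep$.

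Consider a path in $N$ that joins two points $x,y$ of the first piece. If it reaches the cap, it crosses all $2m$ copies of $A_i$, so its length is at least $D\ge d_g(x,y)$. Otherwise, fold it into $M\setminus\cS$ by the map that is the inclusion on each piece. This does not increase its length, because $\widetilde g_i\ge g$. In either case its length is at least $d_g(x,y)$.

Every seam is strictly mean convex from both sides. So $N$ has a smooth PSC metric that is within a factor $1+\ep$ of the glued metric, and as close to it as we wish in $C^\infty$ away from the seams. Let $\ep\to0$, with $i\to\infty$ sufficiently fast. Proposition \ref{prop:excise}(2) gives conclusions (2) and (3), and Lemma \ref{lemm:flat} gives conclusion (1).
\end{proof}

To change the topology of the $N_j$ we need to know that surgery is compatible with our notion of convergence.

\begin{lemm}\label{lemm:surgery}
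Let $(N,\gamma)$ be a smooth closed connected oriented PSC manifold. Let $N'$ be obtained from $N$ by an oriented surgery of codimension $q\ge3$, or by connected sum with a closed connected oriented PSC manifold. Then $(N,\gamma)$ is a volume preserving intrinsic flat limit of PSC metrics on $N'$.
\end{lemm}

\begin{proof}
Gromov and Lawson \cite{GL2} replace the $\delta$-neighborhood of the surgery sphere $\Sigma$ by a PSC hypersurface in $N\times\RR$. Its profile curve has length $O(\delta)$, and it ends in a cylinder over the boundary of a thinner tube about $\Sigma$. The cylinder is then closed by a PSC handle. These parts can be given arbitrarily small volume \cite{PY}. For a connected sum, first rescale the other summand so that its volume is small.

Lengthen the cylinder by the diameter of $N$. This adds volume $O(\delta^{q-1})$. A path between points of the unchanged region either crosses the whole cylinder, or projects to a path in $N$ that is no longer. Lemma \ref{lemm:flat}, with $\cS=\Sigma$, now applies as $\delta\to0$.
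\end{proof}

We also use two facts in dimension $n\ge5$. Let $\pi=\pi_1(M)$, and let $c:M\to B\pi$ be the classifying map. Let $\Omega_n$ denote spin bordism if $M$ is spin, and oriented bordism if the universal cover of $M$ is not spin.
\begin{enumerate}
\item[(B1)] Suppose $[N,f]=[M,c]$ in $\Omega_n(B\pi)$, with $N$ connected. Then $M$ is obtained from $N$ by finitely many surgeries of codimension $\ge3$; see \cite{GL2} and the bordism theorem in \cite[Section 4]{RS}.
\item[(B2)] Every oriented bordism class \cite{GL2}, and every spin bordism class with $\alpha=0$ \cite{St}, contains a connected PSC manifold.
\end{enumerate}

\begin{lemm}\label{lemm:bordism}
If $\cS$ is $\pi_1$-null and $\ep$ is small, then the manifold $N$ in \eqref{eq:N} has a map $f:N\to B\pi$ such that
\[ [M,c]-[N,f]=[M,*]-[N,*]\quad\text{in }\Omega_n(B\pi), \]
where $*$ denotes the constant map.
\end{lemm}

\begin{proof}
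Since $B\pi$ is aspherical, we may homotope $c$ so that $c=*$ on $\{d<\ep\}$. Write $M=W_i\cup E$ and $N=W_i\cup E'$, where $E'$ consists of the neck and the cap. A spin structure on $M$ induces one on $N$ by reflection. Let $f=c$ on $W_i$ and $f=*$ on $E'$. Gluing $M\times[0,1]$ to $\overline N\times[0,1]$ along $W_i\times\{1\}$ shows that
\[ [M,c]-[N,f]=[E\cup\overline{E'},*]. \]
This class is unchanged by the map $B\pi\to\mathrm{pt}\to B\pi$, which gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:same}]
Take $N_j$ as in the proof of Theorem \ref{theo:main}. In the spin case, $\alpha(M)=\alpha(N_j)=0$. In both cases, (B2) gives a connected PSC manifold $P_j$ with $[P_j]=[M]-[N_j]$. By Lemma \ref{lemm:bordism}, $N_j\#P_j$ has a map to $B\pi$ that represents $[M,c]$. By (B1) and repeated use of Lemma \ref{lemm:surgery}, $M$ has a PSC metric within $1/j$ of $(N_j,g_j)$, both in $d_{\cF}$ and in volume.
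\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:schoen}]
If $R(g)\not\equiv0$, then \cite[Corollary 4.2]{LM} gives a conformal singular PSC metric with the same singular set.

Suppose instead that $R(g)\equiv0$ and $\Ric(g)\not\equiv0$. Let $g_t=g-t\chi\Ric(g)$, where $0\le\chi\in C_c^\infty(M\setminus\cS)$ and $\chi\Ric(g)\not\equiv0$. As in the proof of \cite[Theorem 1.7]{LM}, the first eigenvalue of $-a\Delta_{g_t}+R(g_t)$ on $H^1(M)$ vanishes at $t=0$ and has derivative $\Vol_g(M)^{-1}\int\chi|\Ric(g)|^2>0$ there. The potential is bounded, so the first eigenfunction is bounded above and away from zero by De Giorgi--Nash--Moser theory. For small $t>0$ it is the conformal factor of a singular PSC metric with singular set $\cS$.

Either case contradicts Theorem \ref{theo:same}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:spin}]
Clearly (2) implies (1). Assume (1), and take $N$ as in Lemma \ref{lemm:bordism}. Let $X$ be a simply connected spin manifold representing $[N]-[M]$. Then $M\#X$, with its classifying map, represents $[N,f]$. By (B1), applied to $M\#X$, we get (3).

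Assume (3). By \cite[Proposition 2.1]{CFZ}, every closed simply connected manifold of dimension $\ge5$ has a singular PSC metric with one singular point. Apply this to $\overline X$, and take a connected sum at regular points. This gives such a metric on $M\#(X\#\overline X)$. Since $X\#\overline X$ is a spin boundary, (B1) turns it into $S^n$ by surgeries of codimension $\ge3$. The surgery spheres can be moved off the singular point and off the disk used for the sum with $M$. The construction of \cite{GL2} is local, so (2) follows.
\end{proof}

\section{Examples and remarks}

\subsection{Limits that carry no smooth PSC metric}

The manifold $K3\times K3$ has $\widehat A=4$, and by \cite[Proposition 2.1]{CFZ} it has a singular PSC metric with one singular point. By Theorem \ref{theo:main} and its proof, this space is a volume preserving intrinsic flat limit of closed PSC spin manifolds, and the convergence is smooth away from that point. Thus the Lichnerowicz obstruction does not pass to such limits. The example also shows that the $N_j$ in Theorem \ref{theo:main} cannot always be diffeomorphic to $M$.

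\subsection{Obstructions beyond index theory}

Schick \cite{Sch} constructed a spin $5$-manifold with vanishing Rosenberg index and no PSC metric. The index theorem of \cite{CFZ} says nothing about it, but Corollary \ref{coro:schoen} applies. The same holds for any obstruction, known or not, on a manifold that satisfies \eqref{eq:hyp}.

\subsection{What is not proved}

Theorem \ref{theo:main} makes no topological assumption on $\cS$. The applications do, because the cap in \eqref{eq:N} has to be mapped to a point of $B\pi$. So we do not settle Conjecture \ref{conj:schoen} for singular sets that carry essential loops. Nor do we settle it in dimension four, or for non-spin manifolds with spin universal cover. Finally, the neck in \eqref{eq:N} is long, and we make no claim of Gromov--Hausdorff convergence.

\end{document}
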